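# Characteristic numbers of multiply fibred manifolds, and domination by surface bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Church, Farb and Thibault asked which Miller–Morita–Mumford (MMM) numbers of a bundle depend only on the diffeomorphism type of its total space. We answer this in every even fibre dimension: they are exactly the cobordism invariants. Moreover, up to a common multiple, cobordism invariance is the only constraint on the MMM numbers of any finite family of fiberings of one connected manifold.

The method also shows that every closed oriented manifold is dominated by an iterated surface bundle, with degree one in dimension four. Finally, we show that an even-dimensional integral homology class is represented by a connected symplectic manifold if and only if it lifts to complex bordism.

## 1. Introduction

Manifolds are smooth, closed and oriented unless stated otherwise. Cohomology has rational coefficients, except in Section 3.

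### 1.1. Dependence on the fibering

Let $d=2r\ge2$ and $n\ge 2$ be even. For a bundle $\pi:E^{n+d}\to B^n$ and $c\in H^*(BSO(d))$, put $\kappa_c(\pi)=\pi_!\,c(T^vE)$. Let $\mathcal C_d$ be the polynomial algebra on symbols $\kappa_c$ of degree $|c|-d$, linear in $c\in H^{>d}(BSO(d))$. Each $x\in\mathcal C_d^n$ gives an *MMM number*
$$x^\sharp(\pi)=\langle x(\pi),[B]\rangle .$$
For $d=2$ we write $e_j=\kappa_{e^{j+1}}$.

Let $w_1,\dots,w_r$ be the Chern roots and put $s_j=\sum_i w_i^{2j}$. Define
$$\mathcal N=\operatorname{span}\{\kappa_{s_{j_1}\cdots s_{j_l}}:\ 4(j_1+\dots+j_l)=n+d,\ \ 4j_i>n\text{ for all }i\}\subset\mathcal C_d^n .$$
If $4j>n$ then $s_j(TB)=0$, so $s_j(T^vE)=s_j(TE)$. Hence for $x\in\mathcal N$ the number $x^\sharp(\pi)$ is a fixed combination of Pontryagin numbers of $E$. For $d=2$, the space $\mathcal N$ is spanned by $e_{n/2}$ if $n/2$ is odd, and is zero otherwise.

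**Previous results.** Church, Farb and Thibault [CFT] call $x$ *geometric* if $x^\sharp$ depends only on the oriented diffeomorphism type of the total space. They proved that the odd classes $e_{2j-1}$ are geometric. They asked whether the even classes are, and more generally which polynomials are [CFT, Questions 1.3 and 1.5], singling out $e_1^2$ as unknown.

Church, Crossley and Giansiracusa [CCG] solved the cobordism version: $x^\sharp$ depends only on the cobordism class of $E$ exactly when $x\in\mathcal N$. Galatius and Randal-Williams [GR2] studied the relations with characteristic numbers of the fibre, base and total space. These results compare bundles whose total spaces are cobordant. They do not produce different fiberings of the same manifold.

A *surface tower* is a manifold obtained from a point or a circle by repeatedly forming oriented surface bundles with connected fibres of genus at least two. Surface towers are aspherical, and those of even dimension are symplectic [Th].

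**Theorem A.** *Let $d,n\geq2$ be even, and let $v_1,\dots,v_k:\mathcal C_d^n\to\mathbb Q$ be linear maps. The following are equivalent.*

1. *The $v_i$ have the same restriction to $\mathcal N$.*
2. *There are an integer $N\ge1$, connected manifolds $E^{n+d}$ and $B^n$, and bundle projections $\pi_1,\dots,\pi_k:E\to B$ with connected fibres, such that $x^\sharp(\pi_i)=Nv_i(x)$ for all $i$ and all $x\in\mathcal C_d^n$.*

*When $d=2$, one can arrange that every $\pi_i$ is the top stage of a surface tower.*

**Corollary B.** *For $x\in \mathcal C_d^n$ the following are equivalent.*

1. *$x\in\mathcal N$.*
2. *$x$ is geometric.*
3. *Whether $x^\sharp$ vanishes depends only on the total space.*

*In particular, the only geometric homogeneous polynomials of positive degree in $e_1,e_2,\dots$ are the multiples of the odd classes $e_{2j-1}$.*

*Proof.* The implications (1)⇒(2)⇒(3) are clear. If $x\notin\mathcal N$, apply Theorem A with $v_1=0$, $v_2|_{\mathcal N}=0$ and $v_2(x)\neq0$. ∎

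Reversing the orientations of both base and fibre changes the sign of $e_{2j}^\sharp$. Condition (3) shows that the failure of invariance goes beyond this sign. For example, there is a connected aspherical symplectic 6-manifold with three fiberings on which $(e_1^2,e_2)$ takes the values $(0,0)$, $(N,0)$ and $(0,N)$.

We do not treat odd fibre dimensions.

### 1.2. Domination

The bases in Theorem A are built from surface bundles that carry prescribed homology classes of an arbitrary space. This construction has further consequences. Recall that a manifold *dominates* another if it maps to it with nonzero degree.

**Previous results.** Every 3-manifold is dominated by a surface bundle over the circle [BW]. Simply connected 4-manifolds are dominated by products of surfaces (see [A+]), but many aspherical manifolds are not dominated by any product [KL]. See [Hi] for domination by fibred 4-manifolds. Fine and Panov [FP] proved that every even-dimensional manifold receives a map of some positive degree from a symplectic manifold, obtained as a Donaldson submanifold of a twistor space.

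**Theorem C.** *Let $K$ be a path-connected space and let $z\in H_n(K;\mathbb Z)$, where $n\ge1$.*

*(a) Some positive multiple of $z$ is represented by a surface tower.*

*(b) If $n=4$, then $z$ itself is represented by a surface bundle over a surface, with connected base and fibre of genus at least two.*

*(c) If $n$ is even, then $z$ is represented by a connected symplectic manifold, with its symplectic orientation, if and only if $z$ lies in the image of $MU_n(K)\to H_n(K;\mathbb Z)$. The symplectic form can be chosen to vanish on $\pi_2$.*

Taking $z$ to be a fundamental class gives the following.

- Every even-dimensional manifold is dominated by an *aspherical* symplectic manifold.
- Every 4-manifold receives a *degree one* map from a surface bundle over a surface.
- Every almost complex manifold receives a *degree one* map from a connected symplectic manifold.

Part (c) determines exactly which degrees can occur in the Fine–Panov theorem.

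### 1.3. Inputs

The main input is a theorem of Galatius and Randal-Williams [GR1], recalled below. It places no condition on the fundamental group of the background space, so we can apply it repeatedly to its own moduli spaces. Part (c) also uses the Donaldson–Auroux theorem, as does [FP]. The idea of exchanging the two projections on one piece of a section sum is due to Salter [Sa], who used it to construct 4-manifolds with many fiberings.

## 2. Surface bundles with a map to a space

Let $K$ be a connected pointed CW complex; other spaces are replaced by CW approximations when necessary. A *$K$-bundle* over $C$ consists of:

- an oriented surface bundle $p:B\to C$ with closed connected fibres;
- a trivial subbundle $C\times D^2\subset B$;
- a map $f:B\to K$ sending this subbundle to the base point.

Write $y$ for the vertical Euler class. Over a smooth manifold we always take bundles to be smooth.

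Let $MT=\mathbf{MTSO}(2)$ be the Thom spectrum of the negative of the universal oriented plane bundle. Its bottom cell is $\iota:S^{-2}\to MT$. A $K$-bundle has a Pontryagin–Thom map
$$\Lambda:\Sigma^\infty C_+\to MT\wedge K_+ .$$
The Thom isomorphism gives $H_j(MT\wedge K_+)\cong\bigoplus_{i\ge0}H_{j+2-2i}(K)$. If $C$ is a manifold, then
$$\Lambda_*[C]=\big(f_*(y^i\cap[B])\big)_{i\ge0}.\tag{1}$$
Dually, $\Lambda^*$ sends the standard cohomology classes to
$$[j,u]:=p_!(y^jf^*u)\in H^{2j+|u|-2}(C),\qquad u\in H^*(K).$$

Let $\Omega=\Omega^\infty(MT\wedge K_+)$, with base component $\Omega_0$.

**Theorem 2.1** ([GR1, Theorems A and B, and §1.1]). *There is a homotopy commutative topological monoid $\mathcal D$, the moduli space of connected surfaces mapping to $K$ under connected sum, which carries a $K$-bundle. The adjoint $\gamma:\mathcal D\to\Omega$ of its Pontryagin–Thom map is, up to translation, the group completion. In particular*
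$$H_*(\mathcal D;\mathbb Z)[\pi_0\mathcal D^{-1}]\cong H_*(\Omega;\mathbb Z).$$

In the notation of [GR1], take $\theta:BSO(2)\times K\to BO(2)$. Let $\mathcal D$ be the endomorphism monoid in $\mathcal C^\bullet_\theta$ of the equator of a sphere mapping constantly to $K$. Capping off with the two hemispheres gives the $K$-bundle.

For $t\in H_2(K;\mathbb Z)$, say that a path component $K'$ of $\mathcal D$ has *type $t$* if its surfaces have genus at least two and represent $t$.

**Lemma 2.2.** *Fix $t\in H_2(K;\mathbb Z)$.*

*(i) Let $Z$ be a finite connected pointed complex and $\varphi:\Sigma^\infty Z\to MT\wedge K_+$ a map. There are a component $K'$ of type $t$ and a map $\psi:\Sigma^\infty Z\to\Sigma^\infty K'_+$ with $\Lambda\psi\simeq\varphi$.*

*(ii) Let $K$ be finite and $m\ge1$. Let $\mathcal F$ be the free graded-commutative algebra on symbols $[j,u]$ of positive degree, linear in $u\in H^*(K)$. There is a component $K'$ of type $t$ for which $\mathcal F^m\to H^m(K')$ is injective.*

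*Proof.* Let $\bar\gamma:\mathcal D\to\Omega_0$ be obtained from $\gamma$ by translating each component back to $\Omega_0$. Up to homotopy, $\bar\gamma$ is invariant under multiplication by any element of $\mathcal D$.

Let $h$ be a bounded-below spectrum. Localisation is exact, so the Atiyah–Hirzebruch spectral sequence extends the isomorphism of Theorem 2.1 to $h_*$. Hence $\bar\gamma_*:h_*(\mathcal D)\to h_*(\Omega_0)$ is onto.

Since $\pi_0\mathcal D$ is commutative, finitely many components can be multiplied into a single component. Genus and homology class add under connected sum, and every class in $H_2(K;\mathbb Z)$ is represented by a connected surface. One further multiplication therefore gives a component of type $t$. Thus any finitely many elements of $h_*(\Omega_0)$ come from a single component $K'$ of type $t$.

For (ii), apply this to a basis of the finite-dimensional space $H_m(\Omega_0;\mathbb Q)$, and use the standard identification $H^*(\Omega_0)=\mathcal F$.

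For (i), let $h$ be the Spanier–Whitehead dual of $Z$. The adjoint $Z\to\Omega_0$ of $\varphi$ gives an element
$$\Sigma^\infty Z\to\Sigma^\infty Z_+\to\Sigma^\infty(\Omega_0)_+$$
of $h_0(\Omega_0)$, where the first map includes the reduced summand. Lift this element to $\psi\in h_0(K')$. The composite of $\psi$ with the augmentation $\Sigma^\infty K'_+\to S^0$ is null. The map $\Lambda$ differs from the adjoint of $\bar\gamma$ by a map factoring through this augmentation. Hence $\Lambda\psi\simeq\varphi$. ∎

## 3. Proof of Theorem C

In this section coefficients are integral.

### 3.1. Building towers

Starting with $K_0=K$, choose successively a component $K_i$ of type $0$ in the monoid associated with $K_{i-1}$. Composing the Pontryagin–Thom maps gives
$$\Lambda^{(s)}:\Sigma^\infty (K_s)_+\to MT^{\wedge s}\wedge K_+ .$$
For $j\ge1$, call $\xi\in\pi_j(MT^{\wedge s}\wedge K_+)$ *liftable* if it lies in the image of $\Lambda^{(s)}_*$ for some such choice of $K_1,\dots,K_s$.

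By the Thom isomorphism, the Hurewicz image of $\xi$ has components $\xi_\mu\in H_*(K)$, indexed by the monomials $\mu$ in $y_1,\dots,y_s$. The component for the empty monomial is $\xi_1\in H_{j+2s}(K)$.

**Lemma 3.1.** *If $\xi$ is liftable, there are a surface tower $E^{j+2s}$ and a map $F:E\to K$ with $F_*[E]=\xi_1$. Moreover, let $\mu$ be a monomial of degree less than $\dim E$ in the vertical Euler classes of the stages of $E$. Then $F_*(\mu\cap[E])$ is either zero or one of the components of $\xi$.*

*Proof.* Write $\xi=\Lambda^{(s)}_*\zeta$. If $j\ge3$, apply Lemma 2.2(i) to
$$\iota\wedge\zeta:S^{j-2}\to MT\wedge (K_s)_+.$$
This shows that $\iota\wedge\xi\in\pi_{j-2}(MT^{\wedge(s+1)}\wedge K_+)$ is liftable. It has the same components as $\xi$, together with zeros. We may therefore assume $j\in\{1,2\}$.

Represent the Hurewicz image of $\zeta$ in $H_j(K_s)$ by a map $C\to K_s$, where $C$ is a circle or a connected surface of genus at least two. Pull back the $K_{s-1}$-bundle to $C$. Its total space maps to $K_{s-1}$, so we can pull back the next bundle, and so on. This gives a tower $E$ and a map $F:E\to K$. By repeated use of (1), we have $F_*(\mu\cap[E])=\xi_\mu$ for every monomial $\mu$ in $y_1,\dots,y_s$.

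When $j=2$, it remains to consider monomials involving the Euler class of $C$. They give multiples of the components of $\Lambda^{(s)}_*[\mathrm{pt}]$. Each $K_i$ has type $0$, so (1) gives
$$\Lambda_*[\mathrm{pt}]=(0,\chi[\mathrm{pt}],0,\dots),$$
where $\chi$ is the Euler characteristic of the fibre. By induction, all nonzero components of $\Lambda^{(s)}_*[\mathrm{pt}]$ lie in $H_0(K)$. ∎

**Proof of (a).** The stable Hurewicz map is rationally an isomorphism. So a positive multiple of $z$ is the Hurewicz image of some $\xi\in\pi_n(\Sigma^\infty K_+)$. Apply Lemma 3.1 with $s=0$. ∎

For the other parts we use the following form of the Pontryagin–Thom construction. Suppose $M^n\to K$ represents $z$, and $TM$ is stably isomorphic, as an oriented bundle, to a sum of $s$ complex line bundles. Then the composite $S^0\to M^{-TM}\to\Sigma^{2s-n}MT^{\wedge s}\wedge K_+$ defines
$$\xi\in\pi_{n-2s}(MT^{\wedge s}\wedge K_+)\quad\text{with}\quad\xi_1=z.\tag{2}$$

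**Proof of (b).** Represent $z$ by a connected 4-manifold $M$, of signature $\sigma$. Choose an integral lift $c$ of $w_2(M)$; every oriented 4-manifold has one. Then $c^2\equiv\sigma\pmod 8$, so $c^2-3\sigma$ is even.

Taking a connected sum with $\mathbb{CP}^2$ or $\overline{\mathbb{CP}}{}^2$, and adding the new generator to $c$, changes $c^2-3\sigma$ by $-2$ or $+2$. So we may assume $c^2=3\sigma$, still representing $z$. The congruence now forces $\sigma$ to be even, and hence $w_4(M)=0$.

The line bundle $L$ with $c_1(L)=c$ therefore has the same $w_2$, $w_4$ and $p_1$ as $TM$. These classes classify stable oriented bundles over an oriented 4-manifold [DW]. Thus (2) gives $\xi\in\pi_2(MT\wedge K_+)$ with $\xi_1=z$. It is liftable by Lemma 2.2(i) with $Z=S^2$. Apply Lemma 3.1. ∎

### 3.2. Integral symplectic representatives

The use of towers of $\mathbb{CP}^1$-bundles to split tangent bundles in bordism goes back to Ray [Ra].

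**Lemma 3.2.** *Every stably complex manifold $M$ receives a degree one map from a stably complex manifold whose stable tangent bundle is a sum of line bundles.*

*Proof.* Let $M\to\mathrm{Gr}=\mathrm{Gr}_a(\mathbb C^b)$ pull the tautological bundle $\mathcal S$ back to a stable normal bundle of $M$. Put $\mathcal Q=\mathbb C^b/\mathcal S$.

Take a Bott–Samelson resolution $\Gamma\to\mathrm{Gr}$. This map has degree one and factors through the complete flag variety, and $\Gamma$ is an iterated $\mathbb{CP}^1$-bundle. So $T\Gamma$ and the pullbacks of $\mathcal S$ and $\mathcal Q$ are sums of line bundles.

Make the two maps to $\mathrm{Gr}$ transverse and set $M'=M\times_{\mathrm{Gr}}\Gamma$. The projection $M'\to M$ has degree one. Modulo trivial bundles, we have $TM=\mathcal Q$ and
$$-T\mathrm{Gr}=-\mathcal S^*\otimes\mathcal Q=\mathcal S^*\otimes\mathcal S+b\,\mathcal Q^*.$$
Hence $TM'=TM+T\Gamma-T\mathrm{Gr}$ is stably a sum of line bundles. ∎

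We use two results from symplectic topology.

- **Thurston [Th].** Let $p:B\to C$ be an oriented surface bundle over a symplectic manifold $(C,\omega)$, and let $\eta\in H^2(B;\mathbb R)$ be positive on the connected fibre. For large $\lambda$, the class $\eta+\lambda p^*[\omega]$ contains a symplectic form inducing the given orientation.
- **Donaldson–Auroux [Do, Au].** Let $(E,\omega)$ be connected and symplectic, and let $L$ be a line bundle with real first Chern class $[\omega]$. Let $V$ be a complex vector bundle of rank $k$, with $2k<\dim E$. For large $N$, the class $c_k(V\otimes L^N)$ is Poincaré dual to a connected symplectic submanifold.

**Proof of (c).** Symplectic manifolds are almost complex, so the condition is necessary.

Conversely, suppose $z$ lifts to $MU_n(K)$. We may assume that $K$ is a finite connected complex. Lemma 3.2 and (2) give $\xi\in\pi_{n-2s}(MT^{\wedge s}\wedge K_+)$ with $\xi_1=z$. This class factors through $P^{\wedge s}\wedge K_+$ for some finite subspectrum $P\subset MT$.

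We first make $\xi$ liftable by suspending. Put $K_0=K\times(S^2)^k$ and $Z_0=\Sigma^{2k}\Sigma^\infty K_+$. The stable splitting of $S^2_+$ gives a map
$$\psi_0:Z_0\to\Sigma^\infty(K_0)_+$$
which induces $w\mapsto w\times[S^2]^k$ on homology.

Let $Z_i=P^{\wedge i}\wedge Z_0$. For $0\le i\le s$, the dimensions of the cells of $Z_i$ differ from $2k$ by an amount bounded independently of $k$. By the Freudenthal suspension theorem, we can fix $k$ so large that each $Z_i$ is the suspension spectrum of a finite connected complex, and also $n+2k-2s\geq1$.

Now apply Lemma 2.2(i) successively to the maps
$$Z_i=P\wedge Z_{i-1}\xrightarrow{\ \mathrm{incl}\wedge\psi_{i-1}\ }MT\wedge(K_{i-1})_+ .$$
We obtain components $K_i$ of type $0$ and lifts $\psi_i:Z_i\to\Sigma^\infty(K_i)_+$. Since $\Sigma^{2k}\xi$ factors through $Z_s$, the class $(1\wedge\psi_0)_*\Sigma^{2k}\xi$ is liftable.

Lemma 3.1 gives a tower $E^{n+2k}$ and a map $F:E\to K\times(S^2)^k$ with two properties:

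- $F_*[E]=z\times[S^2]^k$;
- for every monomial $\mu$ of degree at most $2k$ in the vertical Euler classes, $F_*(\mu\cap[E])$ has the form $w\times[S^2]^k$.

Let $f:E\to K$ be the first coordinate of $F$. Let $a_1,\dots,a_k\in H^2(E)$ be the pullbacks of the generators of the spheres, and write $a_I=\prod_{i\in I}a_i$. The second property implies
$$f_*(a_I\mu\cap[E])=0\qquad\text{whenever }I\ne\{1,\dots,k\}\text{ and }|\mu|\le 2k.\tag{3}$$

Apply Thurston's theorem at each stage of $E$, with $\eta=-y$ and $\lambda$ an integer. This gives a symplectic form $\omega$ and a line bundle $L$ with real Chern class $[\omega]$, such that $c_1(L)$ is an integral combination of vertical Euler classes.

For large $N$, the Donaldson–Auroux theorem gives a connected symplectic submanifold $S^n\subset E$ dual to $\prod_{i=1}^k(a_i+Nc_1(L))$. Expanding the product and using (3), we get
$$f_*[S]=f_*(a_1\cdots a_k\cap[E])=z.$$
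Finally, $\omega|_S$ vanishes on $\pi_2(S)$ because $E$ is aspherical. ∎

## 4. Fibre sums

Let $X,X'\to B$ be bundles with $d$-dimensional fibres. Suppose they have sections whose normal bundles are identified with a bundle $\nu$, with opposite orientations. Removing tubular neighbourhoods of the sections and gluing gives the fibrewise connected sum $X\#X'\to B$. We have
$$\kappa_c(X\#X')=\kappa_c(X)+\kappa_c(X')-\kappa_c\big(S(\nu\oplus\mathbb R)\big).\tag{4}$$
Indeed, $X\sqcup X'$ and $(X\#X')\sqcup S(\nu\oplus\mathbb R)$ are assembled from the same four pieces. Choose connections of product form near the cuts and integrate Chern–Weil forms over the fibres.

The last term of (4) is a polynomial in the Pontryagin classes of $\nu$, because $\nu\oplus\mathbb R$ has odd rank. It does not depend on the orientation of $\nu$. If the sections are *framed*, meaning that $\nu$ is trivialised, the term vanishes in positive degrees.

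**Lemma 4.1** (compare [Sa]). *Let $\alpha,\beta:W\to B$ be bundle projections, and let $D\subset W$ be the image of a section of $\alpha$. Suppose $\beta|_D=h\alpha|_D$ for a diffeomorphism $h$ of $B$. After precomposing $\beta$ with a diffeomorphism isotopic to the identity and supported near $D$, we have $\beta=h\alpha$ near $D$.*

*Consequently, the total space of a fibre sum of $(W,\alpha)$ with a bundle $\zeta:X\to B$ along $D$ has two bundle projections, $\alpha\cup\zeta$ and $\beta\cup h\zeta$.*

*Proof.* Identify $D$ with $B$ using $\alpha$. By the fibrewise exponential map, both $\alpha$ and $h^{-1}\beta$ restrict near $D$ to projections of tubular neighbourhoods. Uniqueness of tubular neighbourhoods and isotopy extension give the required diffeomorphism. Form the fibre sum inside the region where $\beta=h\alpha$. ∎

For $c\in H^*(BSO(d))$, write its restriction to $BSO(d-2)\times BSO(2)$ as
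$$\sum_j c_j\otimes y^j .$$
Thus $c_j$ is the coefficient of $w_r^j$ in the symmetric polynomial $c(w_1,\dots,w_r)$.

The next lemma strengthens the even-dimensional case of Ebert's independence theorem [Eb] by providing connected fibres and framed sections.

**Lemma 4.2.** *For every even $d\ge0$ and every $n$, there is a bundle $U\to M$ over a connected manifold, with connected $d$-dimensional fibres and a framed section, such that $\mathcal C_d\to H^*(M)$ is injective in degrees at most $n$.*

*Proof.* For $d=0$, take a point; here $\mathcal C_0=\mathbb Q$.

We first show, by induction on $d$, that every nonzero homogeneous $c$ with $|c|\ge d$ has $\kappa_c\neq0$ on some bundle with connected base, connected fibres and a framed section. For $|c|=d>0$, this is the linear independence of the Euler characteristic and the Pontryagin numbers on connected manifolds.

Suppose $|c|>d$. Choose a monomial of $c$ whose last exponent $j$ is its smallest. The other exponents sum to at least $r-1$: this is clear if $j=0$, and otherwise each of them is positive. So $c_j\neq0$ and $|c_j|\ge d-2$.

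By induction, $\kappa_{c_j}(G)\neq0$ for a suitable bundle $G\to K$ with $(d-2)$-dimensional fibres. For a $K$-bundle $(p:B\to C,f)$, the composite $f^*G\to B\to C$ has connected fibres. It has a framed section, because $f$ is constant on $C\times D^2$. Its class $\kappa_c$ is
$$\sum_i[i,\kappa_{c_i}(G)].$$
By Lemma 2.2(ii), this is nonzero on some component $K'$. Hence it is nonzero on some connected manifold $C$ mapping to $K'$. This completes the induction.

Pull finitely many such bundles back to the product of their bases and take the framed fibre sum. By (4), we obtain $U_1\to M_1$ for which $c\mapsto\kappa_c(U_1)$ is injective for $d<|c|\le d+n$.

Let $M=M_1^n$, and let $U$ be the fibre sum of the $n$ pullbacks of $U_1$. Suppose $x\ne0$ has degree at most $n$, and its longest monomials have $l$ factors. The Künneth component of $x(U)$ in $\widetilde H^*(M_1)^{\otimes l}\otimes H^0(M_1^{n-l})$ is the polarisation of the length $l$ part of $x$. It is therefore nonzero. ∎

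## 5. Proof of Theorem A

We saw in the introduction that (2) implies (1). Assume (1).

If $n=2$, then $\mathcal N=\mathcal C_d^2$, so all the $v_i$ are equal. A positive multiple of this functional is realised by pulling the bundle of Lemma 4.2 back to a connected surface, and we take all $\pi_i$ equal. Adding trivial handles makes the base, and the fibre when $d=2$, have genus at least two.

From now on $n\ge4$. Put $m=n-2$.

### 5.1. Choices

For $d\ge4$ and $c\in H^{n+d}(BSO(d))$, we claim that
$$\kappa_c\in\mathcal N\iff c_j=0\ \text{ for }1\le j\le n/2.\tag{5}$$
The right side says that every nonzero exponent in every monomial of $c$ exceeds $n/2$. In a monomial of $c$, the exponents are all even or all odd. They cannot all be odd, since $r(n/2+1)>n/2+r$ for $r\geq 2$. The usual triangular relation between monomial symmetric functions and products of power sums now gives (5).

Take bundles $U\to M$ and $G\to M'$ from Lemma 4.2, with fibre dimensions $d$ and $d-2$. Put
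$$K=M^{k+1}\times(M')^k .$$
Let $U_0,\dots,U_k$ and $G_1,\dots,G_k$ be the pullbacks of $U$ and $G$ to $K$ from the respective factors.

Next we choose $t\in H_2(K;\mathbb Z)$. If $d=2$, take $t=0$. If $d\ge4$, let
$$\mathcal P=\{c\in H^{n+d}(BSO(d)):c_j=0\text{ for }1\le j<n/2\}.$$
By (5) and Lemma 4.2, the kernel of the map $\mathcal P\to H^2(M')$ given by $c\mapsto\kappa_{c_{n/2}}(G)$ consists of those $c$ with $\kappa_c\in\mathcal N$. Since $v_i-v_1$ vanishes on $\mathcal N$, there is $t_i\in H_2(M';\mathbb Q)$ with
$$\langle\kappa_{c_{n/2}}(G),t_i\rangle=(v_i-v_1)(\kappa_c)\qquad\text{for all }c\in\mathcal P.\tag{6}$$
Place $t_i$ in the $i$th factor $M'$ of $K$. Let $t$ be an integral class which is rationally a positive multiple of $\sum t_i$.

Fix a component $K'$ of type $t$ as in Lemma 2.2(ii), so that $\mathcal F^m\to H^m(K')$ is injective.

### 5.2. The base

Let $C$ be any connected $m$-manifold mapping to $K'$, and let $(B_0\to C,f)$ be the induced $K$-bundle. We take $f$ to be smooth. The symbols $[j,u]$ will refer to this bundle. In degree zero, $[0,u]=\langle u,t\rangle$ for $|u|=2$.

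Set $\varepsilon=-1$ if $d=2$, and $\varepsilon=1$ if $d\ge4$. On the torus $\mathbb T^2=\mathbb R^2/\mathbb Z^2$, consider the free involution
$$(a,b)\mapsto(a+\tfrac12,\varepsilon b).$$
Remove small discs about $(0,0)$ and $(\frac12,0)$ which are exchanged by it. To the product of $C$ with this twice-punctured torus, attach symmetrically two copies of $B_0\setminus(C\times\operatorname{int}D^2)$.

The result is an oriented surface bundle $p:B\to C$ with a free fibrewise involution $g$ of degree $\varepsilon$. We orient it to agree with the first copy of $B_0$. Let $\tau$ be its vertical tangent bundle, let $y=e(\tau)$, and let $\chi<0$ be the Euler characteristic of its fibre.

Let $f_+:B\to K$ equal $f$ on the first copy and be constant elsewhere. Put $f_-=f_+g$. For $u,u'$ of positive degree,
$$f_+^*u\cdot f_-^*u'=0,\qquad p_!(y^jf_+^*u)=[j,u],\qquad p_!(y^jf_-^*u)=\varepsilon^{j+1}[j,u].\tag{7}$$
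Also, by (4),
$$p_!(y)=\chi,\qquad p_!(y^j)=(1+\varepsilon^{j+1})[j,1]\quad(j\ge2).\tag{8}$$

We need one more fibrewise map $q:B\to B$. First collapse the two attached copies into their discs in $\mathbb T^2$. Then apply $(a,b)\mapsto(a+\frac12,\frac12)$, regarding the circle $b=\frac12$ as lying in the fibre of $B$. The image of $q$ in each fibre is this circle, on which $q$ is a half-turn. Hence **$q$ has no fixed points and $q^*\tau$ is trivial**.

### 5.3. The total space and its fiberings

We use three kinds of bundles over $B$. All have connected $d$-dimensional fibres.

**End pieces.** For $0\le l\le k$, let $X_l=f_+^*U_l$. It has a framed section, and hence as many disjoint framed sections as we wish.

**Pieces with two projections.** For $1\le l\le k$, let
$$W_l=(f_+^*G_l)\times_CB .$$
Let $\alpha:W_l\to f_+^*G_l\to B$ be the projection through the first factor, and let $\beta:W_l\to B$ be the projection to the second. If $\sigma$ is the framed section of $f_+^*G_l$, then
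$$b\mapsto(\sigma(b),b),\qquad b\mapsto(\sigma(b),gb)$$
are sections of $\alpha$. Their images $D_l$ and $D_l'$ are disjoint because $g$ is free. Their normal bundles are $\tau\oplus\mathbb R^{d-2}$ and $g^*\tau\oplus\mathbb R^{d-2}$.

We have $\beta=\alpha$ on $D_l$ and $\beta=g\alpha$ on $D_l'$. By Lemma 4.1, we may assume that these equalities hold on neighbourhoods of $D_l$ and $D'_l$.

**Connecting pieces.** For $h\in\{1,g\}$, let
$$A(h)=(B\times_CB)\times\mathbb T^{d-2},$$
projected to the first factor $B$, with the opposite of the product orientation. It has the disjoint sections
$$b\mapsto(b,hb,0),\qquad b\mapsto(b,qhb,0).$$
The first has normal bundle $h^*\tau\oplus\mathbb R^{d-2}$. The second is framed.

For each $l=1,\dots,k$, attach the following chain of fibre sums to the single bundle $X_0$:
$$X_0\ \#\ A(1)\ \#_{D_l}\ W_l\ \#_{D'_l}\ A(g)\ \#\ X_l .$$
The two outer sums use framed sections. Let $E$ be the resulting connected oriented manifold.

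Using $\alpha$ on every $W_l$ gives a bundle projection $\pi_0:E\to B$. For $1\le i\le k$, define $\pi_i$ by changing $\pi_0$ on the $i$th chain only. On $W_i$ use $\beta$. On the following two pieces, $A(g)$ and $X_i$, postcompose the projection with $g$. By Lemma 4.1, $\pi_i$ is a bundle projection. Its fibre is a connected sum of connected manifolds.

### 5.4. The MMM classes

Let $|c|>d$. By (4), $\kappa_c(\pi_i)$ is the sum of the classes of the pieces, minus
$$2k\,\kappa_c\big(S(\tau\oplus\mathbb R^{d-1})\big).$$
This correction is a polynomial in $y^2$ without constant term. It is the same for all $i$, because $g^*\tau\cong\tau$ as unoriented bundles.

The pieces contribute
$$\begin{aligned}
\kappa_c(X_l)&=f_+^*\kappa_c(U_l),\\
\kappa_c(W_l,\alpha)&=\sum_j f_+^*\kappa_{c_j}(G_l)\cdot p^*p_!(y^j),\\
\kappa_c(W_l,\beta)&=\sum_j p^*p_!\big(y^jf_+^*\kappa_{c_j}(G_l)\big).
\end{aligned}\tag{9}$$
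Each $A(h)$ contributes $-p^*p_!\,c(\tau)$ if $d=2$, and zero if $d\ge4$.

If $d\ge4$, postcomposing a projection with $g$ replaces $\kappa_c$ by $g^*\kappa_c$. If $d=2$, it also reverses the orientation of the fibre, so it replaces $e_j$ by $(-1)^jg^*e_j$.

For $x\in\mathcal C_d^n$, these formulas together with (7) and (8) express $p_!\,x(\pi_i)$ as a polynomial
$$\Phi_i(x)\in\mathcal F^m .$$
This polynomial is linear in $x$ and independent of $C$, and
$$x^\sharp(\pi_i)=\langle\Phi_i(x),[C]\rangle .$$

By Theorem C(a), every class in $H_m(K';\mathbb Q)$ has a positive multiple represented by a surface tower $C$. For such $C$, the manifold $B$ is a surface tower, and so is each $(E,\pi_i)$ when $d=2$.

It therefore suffices to find a class in $H_m(K';\mathbb Q)$ on which $\Phi_i(x)$ takes the value $v_i(x)$ for all $i$ and $x$. Since $\mathcal F^m$ injects into $H^m(K')$, linear duality reduces this to the following statement.

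**Proposition 5.1.** *If $x_1,\dots,x_k\in\mathcal C_d^n$ satisfy $\sum_{i=1}^k\Phi_i(x_i)=0$, then $\sum_{i=1}^k v_i(x_i)=0$.*

*Proof.* **Step 1: the $x_i$ are linear in the $\kappa_c$ and sum to zero.**

Define a linear map $\rho:\mathcal F^m\to H^n(M^{k+1})$ as follows. For $|u|=n$, it sends $[0,u]$ to the restriction of $u$ to $M^{k+1}\times\mathrm{pt}$. It kills the generators $[j,u]$ with $j>0$, and it kills all decomposable elements.

Expand $x(\pi_i)$ using the formulas above. Call a factor *negligible* if it has positive degree and is one of
$$y^2,\qquad f_+^*\kappa_{c'}(G_l),\qquad p^*p_!(y^j),\qquad p^*p_!\big(y^jf_+^*\kappa_{c'}(G_l)\big).$$

Then $\rho\, p_!$ kills every term containing a negligible factor. If the term contains a factor of one of the last two kinds, its pushforward is divisible by a generator killed by $\rho$. Otherwise its pushforward is a multiple of some $[j,u]$, where either $j>0$ or $u$ restricts to zero on $M^{k+1}$.

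Every contribution to $\kappa_c(\pi_i)$, other than those of the $X_l$, is a sum of terms with negligible factors. Write $\kappa^{(l)}$ for the collection of MMM classes of $U_l$, and regard $x$ as a polynomial function of such a collection. Mixed products vanish by (7), so
$$\rho\,\Phi_i(x)=x\Big(\sum_{0\le l\le k,\ l\ne i}\kappa^{(l)}\Big)+\delta\,x(\kappa^{(i)}).$$
Here $\delta=1$ for $d\ge4$, and $\delta=-(-1)^{n/2}$ for $d=2$.

By Lemma 4.2 and the Künneth theorem, $\mathcal C_d^{\otimes(k+1)}\to H^*(M^{k+1})$ is injective in degree $n$. Thus $\sum_i\rho\,\Phi_i(x_i)=0$ is a polynomial identity in independent variables $\kappa^{(0)},\dots,\kappa^{(k)}$.

Setting all of these except $\kappa^{(0)}$ to zero gives
$$\sum_i x_i=0.\tag{10}$$
Now keep only $a=\kappa^{(0)}$ and $b=\kappa^{(i)}$. Using (10), we obtain
$$x_i(a+b)=x_i(a)+\delta\,x_i(b).$$
If $\delta=-1$, setting $a=0$ gives $x_i=0$. If $\delta=1$, then $x_i$ is an additive polynomial over $\mathbb Q$, and so is linear.

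For $d=2$, this says that $x_i\in\mathcal N$. Hence $\sum v_i(x_i)=v_1(\sum x_i)=0$, and the proof is complete in that case.

**Step 2: the case $d\ge4$.**

Write $x_i=\kappa_{c^{(i)}}$. By (10),
$$\sum_i\big(\Phi_0(x_i)-\Phi_i(x_i)\big)=0.$$
Only the $i$th chain contributes to the $i$th difference. The pieces $A(g)$ and $X_i$ contribute nothing, since $p_!g^*=p_!$. The class $\kappa_c(W_i,\beta)$ pushes forward to zero, since $p_!p^*=0$.

What remains is the pushforward of the classes $\kappa_{c^{(i)}}(W_i,\alpha)$. Put
$$u_j=\sum_i\kappa_{c^{(i)}_j}(G_i)\in H^{n+2-2j}(K).$$
By (7), (8) and (9), our equation becomes
$$\chi\,[0,u_1]+2\sum_{2\le j<n/2}[0,u_j]\,[j,1]+2\langle u_{n/2},t\rangle\,[n/2,1]=0$$
in $\mathcal F^m$. The algebra $\mathcal F$ is free and $\chi\ne0$. Therefore
$$u_j=0\quad(1\le j<n/2),\qquad\langle u_{n/2},t\rangle=0 .$$

The bundles $G_i$ are pulled back from different factors of $K$. So the first equalities give $\kappa_{c_j^{(i)}}(G)=0$ for each $i$ and each $1\le j<n/2$. By Lemma 4.2, $c^{(i)}_j=0$ in this range. That is, $c^{(i)}\in\mathcal P$.

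The last equality, combined with (6), now gives $\sum_i(v_i-v_1)(x_i)=0$. By (10), this is $\sum_iv_i(x_i)=0$. ∎

This completes the proof of Theorem A.
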